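\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label={\textup{(\roman*)}}}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{bigtheorem}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
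\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title[Universal and regular forms over fields of small class number]{Universal and regular quadratic forms over number fields of small class number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E12, 11E20, 11R29, 11R52, 11R80}
\keywords{Universal quadratic form, regular quadratic form, Kitaoka's conjecture, class number, quaternion order}

\begin{document}

\begin{abstract}
We prove that a universal quadratic lattice over a totally real field of discriminant $\Delta$ and class number $h$ has rank at least $c\Delta^c/h$, where $c>0$ is an absolute constant. The degree is arbitrary and the lattice need not be classical. Hence the analogue of Kitaoka's conjecture holds in every rank for fields of bounded class number, and over these fields only finitely many definite quaternion orders have a universal norm form. The same bound, with the narrow class number, holds for all regular lattices of rank at least four. The proof combines a geometric result on vectors of small norm with the recently obtained zero-free half-plane for Hecke $L$-functions.
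\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Lagrange's four-square theorem rarely survives a change of the base field. Siegel \cite{siegel} showed that sums of squares represent all totally positive integers of a totally real field only for $\Q$ and $\Q(\sqrt5)$. Other \emph{universal} forms exist over every totally real field, but they tend to need many variables. Kitaoka conjectured that three variables suffice for only finitely many fields. This was shown in each fixed degree by Kala and Yatsyna \cite{kala-yatsyna}, and the conjecture was recently proved by Kala, Kominers, Oller and Yatsyna \cite{kkoy}.

For more than three variables, the best understood case is that of real quadratic fields. Finitely many of them admit a universal form of rank $7$ \cite{kim-kim-park}, infinitely many admit one of rank $8$ \cite{kim}, and those admitting any given rank have density zero \cite{kyz}. In higher degree, lower bounds for the rank have been obtained for instance by Oller \cite{oller} and by Yatsyna \cite{yatsyna}, who found fields of each degree over which it is arbitrarily large. \emph{Regular} forms, meaning those that represent everything they represent locally, were shown to be rare over real quadratic fields by Kala and Park \cite{kala-park}. These results do not give finiteness as the degree varies, even for four variables.

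Quaternary universal forms arise naturally from quaternions. Dole\v z\'alek \cite{dolezalek} extended Hurwitz's proof of Lagrange's theorem to number fields and found $111$ orders to which it applies. The method needs a maximal order of class number $1$, of which there are finitely many \cite{kirschmer-lorch}, and this forces the base field to have narrow class number $1$. It remains to ask whether the list is finite only because the method is demanding, or because such fields carry few universal forms to begin with.

\bigskip

The goal of this article is to answer this question in every rank, uniformly in the degree. Norm forms of maximal orders are not \emph{classical}, that is, their cross coefficients are not all even, so we have to allow such forms. This is the main difficulty. The usual way of bounding the rank, going back to Blomer and Kala \cite{blomer-kala}, is to show that vectors representing elements of small norm are orthogonal. In a non-classical lattice, not even vectors representing $1$ need be orthogonal, as the Hurwitz order shows, and the missing factor $2$ costs $2^d$ in the norm over a field of degree $d$.

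Our substitute for orthogonality is proved in Section~\ref{sec:small}: in any family of vectors whose values have norm at most $1.01^d$, a proportion depending only polynomially on the rank lies in a single plane. The values taken on a plane come from one ideal class of a CM field, so there are few of them. In Section~\ref{sec:full}, we use this to treat fields of bounded root discriminant, and we treat the other fields by counting inner products. In Section~\ref{sec:main}, we deduce our main result:

\begin{bigtheorem}
There is an absolute constant $c>0$ with the following property. Let $K$ be a totally real number field with discriminant $\Delta$, class number $h$ and narrow class number $h^+$. Let $L$ be a totally positive definite quadratic $\OK$-lattice of rank $r$, not necessarily classical or free.
\begin{enumerate}
\item If $L$ is universal, then $r\geq c\Delta^c/h$.
\item If $L$ is regular and $r\geq4$, then $r\geq c\Delta^c/h^+$.
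\end{enumerate}
In particular, for any $r$ and $H$, only finitely many totally real fields, of all degrees together, have class number at most $H$ and admit a universal lattice of rank $r$.
\end{bigtheorem}

By Minkowski's bound, the rank thus grows exponentially with the degree when the class number is bounded. The class number cannot be omitted from the inequality, because of the fields in \cite{kim}, and a power of $\Delta$ is the correct order of growth (Remark~\ref{rem:upper}). For quaternion orders, we obtain the finiteness statement of Corollary~\ref{cor:orders}.

Apart from classical results, we use one recent theorem, which supplies prime ideals of small norm. It is the zero-free half-plane for Hecke $L$-functions from the preprint \cite{liu}, stated below as Theorem~\ref{thm:zero-free}.

\section{Preliminaries}
\label{sec:prelims}

In this section, we fix the notation and collect the analytic estimates. All implied constants are absolute unless we indicate otherwise; in particular, they do not depend on the degree.

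\subsection{Number fields, quadratic lattices}

Let $K$ be a totally real field of degree $d$, discriminant $\Delta$ and root discriminant $\delta:=\Delta^{1/d}$. The letter $\sigma$ runs through its real embeddings, and $\alpha\preceq\beta$ means $\sigma(\alpha)\leq\sigma(\beta)$ for all $\sigma$. We write $\Nm$ for the absolute norm of an ideal and for the absolute value of the norm of an element. If $U^+$ and $U^2$ are the groups of totally positive units and of squares of units, then $h^+=h\cdot[U^+:U^2]$.

Any number field $F\neq\Q$ with absolute discriminant $\Delta_F$ satisfies $[F:\Q]\ll\log\Delta_F$ by Minkowski's bound. We will also use
\begin{equation}
\label{eq:ideals}
\#\{0\neq\mathfrak a\subseteq\OK\mid \Nm\mathfrak a\leq Y\}\leq \zeta_K(3/2)\,Y^{3/2}\leq 3^dY^{3/2}.
\end{equation}

A \emph{lattice} of rank $r$ is a finitely generated $\OK$-module $L$ spanning an $r$-dimensional totally positive definite quadratic space $(V,Q)$ over $K$. Its \emph{norm ideal} $\n(L)$ is generated by $Q(L)$, and $L$ is \emph{integral} if $\n(L)\subseteq\OK$. We put
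\[
B(\bv,\bw):=Q(\bv+\bw)-Q(\bv)-Q(\bw),
\]
so that $B(L,L)\subseteq\n(L)$, $B(\bv,\bv)=2Q(\bv)$ and
\begin{equation}
\label{eq:cs}
B(\bv,\bw)^2\preceq4Q(\bv)Q(\bw).
\end{equation}
The lattice is \emph{classical} if $B(L,L)\subseteq2\OK$, which we never assume.

\begin{defn}
Let us call $L$ \emph{full} if it represents all totally positive elements of $\n(L)$. It is \emph{universal} if it is full and $\n(L)=\OK$. It is \emph{regular} if it represents each totally positive element of $K$ that is represented by all the completions $L_\p$.
\end{defn}

All random vectors in this article take finitely many values. The following is a form of the Welch bound.

\begin{lemma}
\label{lem:non-orthogonal}
Let $\bv,\bw$ be independent, identically distributed non-zero vectors in a lattice of rank $r$. Then $B(\bv,\bw)\neq0$ with probability at least $1/r$.
\end{lemma}
\begin{proof}
Fix one embedding, and let $\bu,\bu'\in\R^r$ be the unit vectors in the directions of $\bv,\bw$. The symmetric matrix $S:=\E\,\bu\bu^{\mathsf T}$ has trace $1$, so the probability is at least $\E\langle\bu,\bu'\rangle^2=\operatorname{tr}(S^2)\geq1/r$.
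\end{proof}

\subsection{Prime ideals in ideal classes}

\begin{thm}[{\cite{liu}}]
\label{thm:zero-free}
For every finite-order Hecke character $\chi$ of every number field, $L(s,\chi)$ has no zeros with $\re s>31/32$.
\end{thm}

In fact, Liu obtains the half-plane $\re s>7/8$, extending the result of \cite{openai} for $\Q$ and $\Q(\sqrt{-3})$. See the introduction of \cite{banks} for an account of this and of a second proof with the constant $31/32$. Any absolute constant smaller than $1$ would serve us equally well.

Let $\chi$ be a primitive finite-order Hecke character of a field $F$ of degree $n$, and let $A_\chi$ be the product of $\Delta_F$ and the norm of the conductor. By \cite[Lemmas 5.4 and 5.6]{lagarias-odlyzko}, there are $O(\log A_\chi+n\log(|t|+2))$ non-trivial zeros $\rho$ with ordinate within $1$ of $t$. Up to an error of the same size, the left-hand side below is the sum of $1/(s-\rho)$ over these zeros. Hence Theorem~\ref{thm:zero-free} gives
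\begin{equation}
\label{eq:log-derivative}
\frac{L'}{L}(s,\chi)+\frac{\mathbf 1_{\chi=1}}{s-1}\ll\log A_\chi+n\log(|t|+2)
\end{equation}
for $0.99\leq\re s\leq2$ and $t=\operatorname{Im}s$.

Let us fix a smooth function $\varphi\geq0$ supported in $[\frac12,1]$ with $\int\varphi=1$, and define the \emph{weight} of a prime ideal as $w_x(\p):=\varphi(\Nm\p/x)\log\Nm\p$.

\begin{lemma}
\label{lem:primes}
Let $\mathcal C$ be a narrow ideal class of a number field $F\neq\Q$ with narrow class number $h_F^+$. Then for $x\geq2$,
\[
\sum_{\p\in\mathcal C}w_x(\p)=\frac{x}{h_F^+}+O(x^{0.99}\log\Delta_F).
\]
\end{lemma}
\begin{proof}
For a character $\chi$ of the narrow class group, Mellin inversion gives
\[
\sum_{\mathfrak a}\chi(\mathfrak a)\Lambda(\mathfrak a)\varphi\Bigl(\frac{\Nm\mathfrak a}x\Bigr)=-\frac1{2\pi i}\int_{\re s=2}\frac{L'}{L}(s,\chi)\tilde\varphi(s)x^s\,ds,
\]
where the Mellin transform $\tilde\varphi$ decays rapidly. Moving the contour to $\re s=0.99$ and using \eqref{eq:log-derivative}, we obtain $\mathbf 1_{\chi=1}x+O(x^{0.99}\log\Delta_F)$. Higher prime powers contribute $O([F:\Q]\sqrt x\log x)$, which the error term absorbs. It remains to average over $\chi$.
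\end{proof}

\subsection{Class numbers of CM fields}

We need the unconditional discriminant bound of Odlyzko and Poitou, with the contribution of prime ideals retained.

\begin{thm}[{\cite{poitou}, see also \cite{odlyzko-survey}}]
\label{thm:odlyzko}
Given $y$ and $\varepsilon>0$, every totally real field of sufficiently large degree $d$ satisfies
\[
\log\delta\geq\log60.8+\frac4d\sum_{\Nm\p\leq y}\frac{\log\Nm\p}{\Nm\p+1}-\varepsilon.
\]
\end{thm}

The use of such bounds to estimate relative class numbers goes back to Stark and Odlyzko (see \cite{odlyzko}). The point is that $60.8>4\pi^2$.

\begin{prop}
\label{prp:cm}
Let $\delta_0$ be given. If $\delta\leq\delta_0$ and $d$ is large in terms of $\delta_0$, then every totally imaginary quadratic extension $E/K$ with $\Delta_E\leq5^d\Delta^2$ has class number $h_E\geq1.2^d$.
\end{prop}
\begin{proof}
Let $\chi$ be the character of $E/K$. The class number formula and $\Delta_E\geq\Delta^2$ give
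\[
h_E\geq\frac{(\Delta_E/\Delta)^{1/2}}{(2\pi)^d}L(1,\chi)\geq\Bigl(\frac{\sqrt\delta}{2\pi}\Bigr)^dL(1,\chi).
\]
Let $0<\varepsilon<1$ and choose $y$ with $\sum_{m>y}m^{-1-\varepsilon}\leq\varepsilon$. We integrate \eqref{eq:log-derivative} over $[1,1+\varepsilon]$ and then use the Euler product. As there are at most $d$ prime ideals of any given norm, this yields
\[
\log L(1,\chi)\geq\log L(1+\varepsilon,\chi)-O_{\delta_0}(\varepsilon d)\geq-\sum_{\Nm\p\leq y}\log\Bigl(1+\frac1{\Nm\p}\Bigr)-O_{\delta_0}(\varepsilon d).
\]
We have $\frac{2\log q}{q+1}\geq\log(1+\frac1q)$ for all integers $q\geq2$, so Theorem~\ref{thm:odlyzko} implies
\[
\frac1d\log h_E\geq\log\frac{\sqrt{60.8}}{2\pi}-O_{\delta_0}(\varepsilon).
\]
Since $\sqrt{60.8}/(2\pi)>1.24$, it suffices to take $\varepsilon$ small.
\end{proof}

\section{Vectors of small norm}
\label{sec:small}

In an integral lattice, the reflections in vectors representing units generate a finite reflection group. If such a group has very many reflections compared with its rank, most of them come from dihedral components. In this section, we show that a similar statement holds for vectors whose values have norm up to $1.01^d$. This resembles Breuillard's height gap theorem \cite{breuillard}, but we need polynomial dependence on the rank, and our proof is a direct one.

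\subsection{Random determinants}

Let us put $e_k:=2$ for odd $k$ and $e_k:=1$ for even $k$. We use the well-known expression of an expected determinant as the volume of a zonotope \cite{vitale}.

\begin{lemma}
\label{lem:determinant}
Let $k\geq3$ and let $\bu_1,\dots,\bu_k$ be independent, identically distributed unit vectors in $\R^k$. Then
\[
(2^k/e_k)^{1/2}\cdot\E\,|\det(\bu_1,\dots,\bu_k)|\leq0.991^k.
\]
\end{lemma}
\begin{proof}
Denote the left-hand side by $y_k$, and suppose the vectors take the value $\mathbf a_i$ with probability $p_i$. The zonotope $P:=\sum_ip_i[-\mathbf a_i,\mathbf a_i]$ has volume
\[
2^k\sum_{i_1<\dots<i_k}p_{i_1}\cdots p_{i_k}|\det(\mathbf a_{i_1},\dots,\mathbf a_{i_k})|=\frac{2^k}{k!}\,\E\,|\det(\bu_1,\dots,\bu_k)|.
\]
Let $\omega_k$ be the volume of the unit ball in $\R^k$. The support function $\sum_ip_i|\langle\mathbf a_i,\cdot\rangle|$ of $P$ has mean value $m=2\omega_{k-1}/(k\omega_k)$ on the unit sphere. Urysohn's inequality \cite{schneider} states that $\vol P\leq\omega_km^k$, so
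\[
y_k\leq(2^k/e_k)^{1/2}\,\frac{k!\,\omega_{k-1}^k}{k^k\,\omega_k^{k-1}}.
\]
This gives
\[
y_3\leq\frac\pi4,\qquad y_4\leq\frac{256}{27\pi^2}<0.961,\qquad y_5<0.59,\qquad y_6<0.72,
\]
which suffices, as $0.991^4>0.964$ and $0.991^6>0.94$.

For $k\geq7$, let $S:=\E\,\bu_1\bu_1^{\mathsf T}$, a positive semidefinite matrix of trace $1$. By the Cauchy--Binet formula, $\E\det(\bu_1,\dots,\bu_k)^2=k!\det S\leq k!/k^k$. Hence $y_k^2\leq t_k:=2^kk!/k^k$. We finish by noting that $t_7<0.79<0.991^{14}$ and that $t_{k+1}/t_k=2(1+\frac1k)^{-k}<0.79<0.991^2$ for $k\geq7$.
\end{proof}

\subsection{Concentration in a plane}

Integrality bounds a determinant from below only when it is non-zero. We therefore first pass to a subspace in which random vectors are rather likely to form a basis.

\begin{prop}
\label{prp:plane}
Let $L$ be an integral lattice of rank $r$. Let $\mu$ be a finitely supported probability measure on the non-zero vectors $\bv\in L$ with $\Nm Q(\bv)\leq1.01^d$. Then some subspace $W$ spanned by at most two vectors from the support of $\mu$ satisfies $\mu(W)\geq r^{-500}$.
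\end{prop}
\begin{proof}
Choose a non-zero subspace $W\subseteq V$ that maximizes $\mu(W)/(\dim W)^{500}$, and let $k:=\dim W$. By maximality, $W$ is spanned by vectors from the support, and comparison with $V$ gives $\mu(W)\geq r^{-500}$. Suppose for the sake of contradiction that $k\geq3$.

Let us draw $\bv_1,\dots,\bv_k$ independently from $\mu$ conditioned on $W$. Again by maximality, an $i$-dimensional subspace of $W$ has conditional measure at most $(i/k)^{500}$. The probability $p$ that we draw a basis of $W$ therefore satisfies
\[
\log p\geq\sum_{i=1}^{k-1}\log\bigl(1-(i/k)^{500}\bigr)\geq k\int_0^1\log(1-t^{500})\,dt=-\sum_{j\geq1}\frac{k}{j(500j+1)}\geq-\frac{\pi^2k}{3000}.
\]

For each $\sigma$, identify $W\otimes_\sigma\R$ isometrically with $\R^k$. Let $D_\sigma$ be the absolute value of the determinant of the unit vectors in the directions of $\bv_1,\dots,\bv_k$. Then $G:=\det(B(\bv_i,\bv_j))\in\OK$ satisfies
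\[
\sigma(G)=2^kD_\sigma^2\prod_{i=1}^k\sigma(Q(\bv_i)).
\]
The Gram matrix is alternating modulo $2$, so $G\in e_k\OK$. Whenever we draw a basis, we thus have $\Nm G\geq e_k^d$, and so
\[
\frac1d\sum_\sigma D_\sigma\geq\Bigl(\prod_\sigma D_\sigma\Bigr)^{1/d}\geq(e_k/2^k)^{1/2}\,1.01^{-k/2}.
\]
Taking expectations and applying Lemma~\ref{lem:determinant} at each $\sigma$, we get $0.991^k\geq p\cdot1.01^{-k/2}$. This is a contradiction, because $e^{-\pi^2/3000}/\sqrt{1.01}>0.9917$.
\end{proof}

\subsection{Values taken on a plane}

Next we recall the correspondence between binary lattices and ideals, in the form we need.

\begin{lemma}
\label{lem:binary}
Let $M$ be an integral lattice of rank $2$ whose space is spanned by two vectors of $M$ with values of norm at most $1.01^d$. This space can be identified with a totally imaginary quadratic extension $E/K$ with $\Delta_E\leq5^d\Delta^2$, so that $Q=a\Nm_{E/K}$ for some $a\in K^\times$. With $\mathfrak A:=\mathcal O_EM$, every non-zero $\bv\in M$ satisfies
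\begin{equation}
\label{eq:binary}
Q(\bv)\OK=\n(M)\cdot\Nm_{E/K}(\bv\mathfrak A^{-1}),
\end{equation}
where $\bv\mathfrak A^{-1}$ is an integral ideal in the class of $\mathfrak A^{-1}$.
\end{lemma}
\begin{proof}
Let the two vectors be $\bv_1,\bv_2$, and put $a:=Q(\bv_1)$, $b:=B(\bv_1,\bv_2)$ and $D:=4aQ(\bv_2)-b^2$. Completing the square gives the identification with $E:=K(\sqrt{-D})$. As $\frac12(b+\sqrt{-D})$ is an algebraic integer, $\Delta_E\leq\Delta^2\Nm D\leq(4\cdot1.01^2)^d\Delta^2$.

For \eqref{eq:binary}, it suffices to show $\n(M)=a\Nm_{E/K}\mathfrak A$. This follows if for each $\p$, some element of $M$ has the same valuation as $\mathfrak A$ at all primes above $\p$. That is clear when there is one such prime. When there are two, take $\bw_1,\bw_2\in M$ that work for the first and the second prime respectively; then one of $\bw_1$, $\bw_2$, $\bw_1+\bw_2$ works for both.
\end{proof}

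\begin{cor}
\label{cor:units}
If $K$ admits a universal lattice $L$ of rank $r$, then $h^+\leq2r^{500}h$.
\end{cor}
\begin{proof}
For each class in $U^+/U^2$, choose one vector representing a unit of this class. By Proposition~\ref{prp:plane}, at least $r^{-500}[U^+:U^2]$ of these vectors lie in a subspace $W$ spanned by at most two of them. A line contains at most one. If $W$ is a plane, then \eqref{eq:binary} for $M:=L\cap W$ shows that each chosen vector in $W$ generates $\mathfrak A$. Their values thus lie in one coset of $\Nm_{E/K}(\mathcal O_E^\times)$. This group contains $U^2$ with index at most $2$, since the roots of unity and the units of $K$ generate a subgroup of index at most $2$ in $\mathcal O_E^\times$ \cite[Theorem 4.12]{washington}. So $W$ contains at most two chosen vectors.
\end{proof}

\section{Bounding the rank of a full lattice}
\label{sec:full}

In this section, we prove the following statement, to which both parts of the main Theorem will be reduced.

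\begin{thm}
\label{thm:full}
There are absolute constants $\kappa>0$ and $\Delta_0$ such that if $\Delta\geq\Delta_0$, then the rank $r$ of any full lattice over $K$ satisfies $rh^+>\Delta^\kappa$.
\end{thm}

\begin{convention}
Throughout this section, let $0<\kappa\leq10^{-5}$, let $\Delta$ be sufficiently large in terms of $\kappa$, and let $L$ be a full lattice of rank $r$ with $rh^+\leq\Delta^\kappa$. We put $Z:=\Delta^{200\kappa}$.
\end{convention}

Any quantity that is $O(\log\Delta)$ is now at most $\Delta^\kappa$. Lemma~\ref{lem:primes} therefore gives
\begin{equation}
\label{eq:weight}
\sum_{\p\in\mathcal C}w_x(\p)\geq\frac{x}{2h^+}\qquad\text{for all $x\geq Z$}
\end{equation}
and all narrow classes $\mathcal C$ of $K$. In particular, each narrow class contains a prime of norm at most $Z$. Scaling $Q$ by a totally positive element preserves fullness, so we may assume that $\n:=\n(L)$ is integral and $\Nm\n\leq Z$.

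Let $\mathcal P$ be the set of primes in the narrow class of $\n^{-1}$. As $L$ is full, we may fix for each $\p\in\mathcal P$ a vector $\bv_\p\in L$ with
\[
Q(\bv_\p)\OK=\n\p.
\]
For $x\geq Z$, let $\mu_x$ be the probability measure on $\mathcal P$ proportional to $w_x$. It is supported on primes of norm at most $x$.

\subsection{Bounding the root discriminant}

We first show that $\delta$ is bounded. By \eqref{eq:cs}, a non-zero inner product bounds a product of two values from below in every embedding. Using this twice, we will confine many products of four primes to a few boxes, which cannot hold all of them.

\begin{lemma}
\label{lem:boxes}
Let $Y\geq\Delta$ and let $\eta\in K^\times$ satisfy $Y/\Nm\eta\leq256^d\Delta^2$. The number of $z\in\OK$ with $\Nm z\leq Y$ and $|\sigma(z)|\geq|\sigma(\eta)|$ for all $\sigma$ is at most $(C\log2\delta)^d\,Y/\sqrt\Delta$, where $C$ is absolute.
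\end{lemma}
\begin{proof}
We may assume $\Nm\eta\leq Y$. Let $J:=d+\lfloor\log_2(Y/\Nm\eta)\rfloor$, so that $J\ll d\log2\delta$. For each $z$ in question, the non-negative integers $\lceil\log_2|\sigma(z/\eta)|\rceil$ have sum at most $J$. Hence $z$ lies in a box
\[
|\sigma(z)|\leq s_\sigma:=2^{j_\sigma}|\sigma(\eta)|,\qquad j_\sigma\in\Z_{\geq0},\quad\sum_\sigma j_\sigma=J.
\]
There are at most $\binom{J+d}d\leq(e(J+d)/d)^d$ such boxes, and each has $Y\leq\prod_\sigma s_\sigma\leq2^dY$.

By Poisson summation, the number of elements of $\OK$ in one box is at most
\[
e^{\pi d}\sum_{z\in\OK}e^{-\pi\sum_\sigma(\sigma(z)/s_\sigma)^2}=e^{\pi d}\,\frac{\prod_\sigma s_\sigma}{\sqrt\Delta}\sum_{\lambda\in\OK^\vee}e^{-\pi\sum_\sigma(s_\sigma\sigma(\lambda))^2},
\]
where $\OK^\vee$ is the codifferent. A non-zero $\lambda\in\OK^\vee$ has $\Nm\lambda\geq1/\Delta$, so $\max_\sigma|s_\sigma\sigma(\lambda)|\geq1$. Each half-open unit cube thus contains at most one of the points $(s_\sigma\sigma(\lambda))_\sigma$. The last sum is therefore at most $(2\sum_{m\geq0}e^{-\pi m^2})^d\leq3^d$, and the Lemma follows.
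\end{proof}

\begin{prop}
\label{prp:root-discriminant}
We have $\delta\leq\delta_0$ for an absolute constant $\delta_0\geq3$, independent of $\kappa$.
\end{prop}
\begin{proof}
Let $x:=\Delta^{1/4}\geq Z$ and draw $\p_1,\dots,\p_4$ independently from $\mu_x$. By \eqref{eq:weight}, any single prime is drawn with probability at most $\Delta^{2\kappa}/x$. Hence the ideal $\mathfrak a:=\n^4\p_1\p_2\p_3\p_4$ takes any given value with probability at most $24\Delta^{8\kappa-1}$. We will show that it often lies in a small set.

Let us denote $\alpha_i:=Q(\bv_{\p_i})$ and
\[
\beta:=B(\bv_{\p_1},\bv_{\p_2}),\qquad\beta':=B(\bv_{\p_3},\bv_{\p_4}).
\]
By Lemma~\ref{lem:non-orthogonal}, there is a narrow class $\mathcal C$ such that with probability at least $1/(rh^+)$, we have $\beta\neq0$ and $\beta\OK\in\mathcal C$. Let us then call the pair $(\p_1,\p_2)$ \emph{good}. The class $\mathcal C^{-1}$ consists of principal ideals, so it contains $\xi\OK$ for some $\xi\in\OK$ with $\Nm\xi\leq Z$.

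For each good pair, fix a unit $\varepsilon$ such that $\varepsilon\xi\beta$ is totally positive. This element lies in $\n$, so we may also fix $\bw\in L$ with $Q(\bw)=\varepsilon\xi\beta$. The same rule assigns $\varepsilon'$ and $\bw'$ to $(\p_3,\p_4)$ when that pair is good. Conditionally on both pairs being good, $\bw$ and $\bw'$ are independent and identically distributed. By Lemma~\ref{lem:non-orthogonal} again, the event
\begin{equation}
\label{eq:event}
\text{both pairs are good and}\quad\tau:=B(\bw,\bw')\neq0
\end{equation}
has probability at least $\Delta^{-3\kappa}$.

Suppose that \eqref{eq:event} occurs. From \eqref{eq:cs}, we get $\Nm\beta,\Nm\beta'\leq2^dZx$ and then $\Nm\tau\leq4^dZ^2x$. By \eqref{eq:ideals}, there are at most $24^dZ^3\Delta^{3/8}$ possibilities for the ideal $\tau\OK$. Let us fix a generator $\tau_0$ of each of them. Further, \eqref{eq:cs} gives
\[
\tau^4\preceq16(\varepsilon\varepsilon')^2\xi^4\beta^2\beta'^2\preceq256(\varepsilon\varepsilon')^2\xi^4\alpha_1\alpha_2\alpha_3\alpha_4.
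\]
Multiplying by the unit $(\tau_0/\tau)^4$, we see that $\mathfrak a$ has a generator $z\succeq\eta:=(\tau_0/(4\xi))^4$. Here $\Nm z\leq Y:=Z^4\Delta$ and $Y/\Nm\eta\leq256^dZ^8\Delta\leq256^d\Delta^2$. So by Lemma~\ref{lem:boxes}, each $\tau_0$ leaves at most $(C\log2\delta)^dZ^4\Delta^{1/2}$ possibilities for $\mathfrak a$.

Comparing the two estimates for the probability of \eqref{eq:event}, we obtain
\[
\Delta^{-3\kappa}\leq24^dZ^3\Delta^{3/8}\cdot(C\log2\delta)^dZ^4\Delta^{1/2}\cdot24\Delta^{8\kappa-1}.
\]
This implies $\Delta^{1/8-1411\kappa}\leq(576C\log2\delta)^d$. Since $\kappa\leq10^{-5}$, we arrive at $\delta^{1/10}\leq576C\log2\delta$, which bounds $\delta$.
\end{proof}

\subsection{Fields of bounded root discriminant}

There are infinitely many totally real fields of bounded root discriminant, for instance in class field towers, and the losses of size $C^d$ make the previous argument useless for them. For these fields, however, $1.01^d$ is at least a fixed power of $\Delta$, so Section~\ref{sec:small} applies to many of the vectors $\bv_\p$.

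\begin{proof}[Proof of Theorem~\ref{thm:full}]
Take $\kappa:=10^{-8}/\log\delta_0$, and suppose for the sake of contradiction that $L$ is as in the Convention. By Proposition~\ref{prp:root-discriminant}, we have $\delta\leq\delta_0$. Thus $\Delta^\kappa\leq e^{10^{-8}d}$, and $d$ is as large as we wish.

Let $x:=1.005^d$. Since $Z\leq1.004^d$, we have $x\geq Z$ and $Zx\leq1.01^d$. We may therefore apply Proposition~\ref{prp:plane} to the vectors $\bv_\p$ with $\p$ drawn from $\mu_x$. Together with \eqref{eq:weight}, it gives a subspace $W$, spanned by at most two of these vectors, for which
\begin{equation}
\label{eq:lower}
S:=\sum_{\p\in\mathcal P,\ \bv_\p\in W}w_x(\p)\geq\frac{x}{2h^+r^{500}}\geq\frac12\,x\Delta^{-500\kappa}.
\end{equation}

Now we bound $S$ from above. If $W$ is a line, the sum has only one term, because a quotient of two distinct primes is not a square. Otherwise, we apply Lemma~\ref{lem:binary} to $M:=L\cap W$. Each $\p$ in the sum satisfies
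\[
\p=\bigl(\n(M)\n^{-1}\bigr)\cdot\Nm_{E/K}(\bv_\p\mathfrak A^{-1}),
\]
and both factors are integral. At least two distinct primes occur, so the first factor is trivial. Thus $\bv_\p\mathfrak A^{-1}$ is a prime of $E$ above $\p$, it has the same absolute norm as $\p$, and it lies in a fixed ideal class. We have $h_E\geq1.2^d>x$ by Proposition~\ref{prp:cm}, and $\log\Delta_E\ll\log\Delta$. Hence Lemma~\ref{lem:primes}, applied to $E$, gives
\[
S\leq\frac x{h_E}+O(x^{0.99}\log\Delta_E)\ll x^{0.99}\log\Delta.
\]
The final bound also holds when $W$ is a line. Combined with \eqref{eq:lower}, it yields
\[
1.005^{d/100}=x^{0.01}\leq\Delta^{501\kappa}\leq e^{501\cdot10^{-8}d},
\]
which is false.
\end{proof}

\section{Universal lattices, regular lattices and quaternion orders}
\label{sec:main}

In this short section, we deduce the main Theorem and return to quaternions. Regular lattices are reduced to full ones by a variant of Watson's transformations \cite{watson}.

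\begin{lemma}
\label{lem:watson}
If $K$ admits a regular lattice of rank $r\geq4$, then it admits a full lattice of rank $r$.
\end{lemma}
\begin{proof}
For a lattice $L$ of rank $r$, let $\mathfrak d(L)$ be the product of $\n(L)^{-r}$ and the ideal generated by all $\det(B(\bv_i,\bv_j))$ with $\bv_1,\dots,\bv_r\in L$. This is a non-zero integral ideal. Let us call a regular lattice of rank $r$ \emph{minimal} if it has the least possible $\Nm\mathfrak d(L)$. It suffices to prove that for minimal $L$ and any $\p$, the completion $L_\p$ represents every non-zero element of $\n(L)_\p$.

Let $\nu$ generate $\n(L)_\p$, and let $q$ be the non-zero quadratic form induced by $\nu^{-1}Q$ on $L/\p L$. Suppose first that $q$ has a zero outside the radical of its bilinear form. Then there are $\bv,\bw\in L$ such that the polynomial $\nu^{-1}Q(t\bv+\bw)$ has degree exactly $1$ modulo $\p$. By Hensel's lemma, it takes all values in $\mathcal O_{K,\p}$, and we are done.

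Otherwise, the zeros of $q$ form a subspace of the radical, and $q$ is anisotropic on the quotient by this subspace. The quotient thus has dimension $j\in\{1,2\}$. Hence
\[
L':=\{\bv\in L\mid Q(\bv)\in\p\,\n(L)\}
\]
is a sublattice of index $\p^j$, and $\n(L')=\p^e\n(L)$ for some $e\geq1$. It is regular: a totally positive element that $L'$ represents locally lies in $\p\,\n(L)$ and is represented by a vector of $L$, which then belongs to $L'$.

Now $\mathfrak d(L')=\p^{2j-re}\mathfrak d(L)$, so minimality forces $r=4$, $j=2$ and $e=1$, and $L'$ is again minimal. An anisotropic binary form over a finite field is non-singular and takes all non-zero values. So $L_\p$ represents all generators of $\n(L)_\p$, by Hensel's lemma. Any other non-zero $\alpha\in\n(L)_\p$ lies in $\n(L')_\p$. It is represented by $L'_\p\subseteq L_\p$ by induction on the valuation of $\alpha\,\n(L)^{-1}$, carried out for all minimal lattices at once.
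\end{proof}

\begin{proof}[Proof of the main Theorem]
Let $\Delta\geq\Delta_0$. A universal lattice is full, so Theorem~\ref{thm:full} and Corollary~\ref{cor:units} give
\[
\Delta^\kappa<rh^+\leq2(rh)^{501}.
\]
For a regular lattice of rank $r\geq4$, Lemma~\ref{lem:watson} and Theorem~\ref{thm:full} give $rh^+>\Delta^\kappa$. Both parts follow for a small enough $c$, and decreasing $c$ further makes them trivial for $\Delta<\Delta_0$. The last assertion holds because there are finitely many number fields of bounded discriminant.
\end{proof}

\begin{cor}
\label{cor:orders}
Let $H$ be given. Up to isomorphism, there are only finitely many orders with a universal norm form in totally definite quaternion algebras over totally real fields of class number at most $H$.
\end{cor}
\begin{proof}
By the main Theorem, we may fix the field $K$. Let us fix a totally positive non-square $\alpha\in\OK$. An order $\mathcal G$ with a universal norm form contains an element $\mathbf x\notin K$ with $\nrd(\mathbf x)=\alpha$. Since $\trd(\mathbf x)^2\preceq4\alpha$, the field $K(\mathbf x)$ belongs to a finite list of quadratic extensions. Choose an inert prime for each of them, and fix a totally positive $\beta\in\OK$ of valuation $1$ at all these primes.

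There is a $\mathbf y\in\mathcal G$ with $\nrd(\mathbf y)=\beta$, and $\mathbf y\notin K(\mathbf x)$ by the choice of $\beta$. Then $\OK+\OK\mathbf x+\OK\mathbf y+\OK\mathbf x\mathbf y$ is a suborder of $\mathcal G$ (cf. \cite[Lemma 1.1]{dolezalek}). Its multiplication table is determined by the reduced traces of $\mathbf x$, $\mathbf y$ and $\mathbf x\mathbf y$, which take finitely many values by \eqref{eq:cs}. Finally, each order has only finitely many superorders.
\end{proof}

\begin{rem}
\label{rem:upper}
Part (i) of the main Theorem has the right shape. Every totally positive integer is a sum of ones of norm at most $\Delta$ \cite{kala-yatsyna}, and by \eqref{eq:ideals}, these form at most $6^d\Delta^{3/2}$ classes modulo $U^2$. Every sum of squares in $\OK$ is a sum of $e^{O(\sqrt d)}$ squares \cite{lifting, bcil}. So each $K\neq\Q$ admits a diagonal universal form of rank $\Delta^{O(1)}$. Over such fields of bounded class number, the least rank $m(K)$ of a universal lattice thus satisfies $\log m(K)\asymp\log\Delta$, uniformly in the degree.
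\end{rem}

To conclude, let us point out what we have not proved. One expects that $m(K)$ tends to infinity with the degree, whatever the class number. Our Theorem shows only that along a sequence of fields violating this, the class number would have to grow exponentially with the degree. Such fields might have too few principal ideals of norm at most $1.01^d$ for Proposition~\ref{prp:plane} to be of use. Even for quaternary forms, we do not know how to exclude them.

\begin{thebibliography}{99}

\bibitem{banks} W. D. Banks, \emph{Landau--Siegel zeros over a base field and effective Brauer--Siegel}, arXiv:2610.31402.

\bibitem{bcil} C. N. Beli, W. K. Chan, M. I. Icaza, J. Liu, \emph{On a Waring's problem for integral quadratic and Hermitian forms}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem{blomer-kala} V. Blomer, V. Kala, \emph{Number fields without $n$-ary universal quadratic forms}, Math. Proc. Cambridge Philos. Soc. \textbf{159} (2015).

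\bibitem{breuillard} E. Breuillard, \emph{A height gap theorem for finite subsets of $\mathrm{GL}_d(\overline{\Q})$ and nonamenable subgroups}, Ann. of Math. \textbf{174} (2011).

\bibitem{dolezalek} M. Dole\v z\'alek, \emph{Generalizing Hurwitz's quaternionic proof of Lagrange's and Jacobi's four-square theorems}, arXiv:2409.16970.

\bibitem{kkoy} V. Kala, S. D. Kominers, M. Oller, P. Yatsyna, \emph{Kitaoka's Conjecture on universal quadratic forms is true}, arXiv:2611.37744.

\bibitem{kala-park} V. Kala, D. Park, \emph{Regular quadratic lattices are rare over real quadratic fields}, arXiv:2611.27574.

\bibitem{lifting} V. Kala, P. Yatsyna, \emph{Lifting problem for universal quadratic forms}, Adv. Math. \textbf{377} (2021).

\bibitem{kala-yatsyna} V. Kala, P. Yatsyna, \emph{On Kitaoka's conjecture and lifting problem for universal quadratic forms}, Bull. Lond. Math. Soc. \textbf{55} (2023).

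\bibitem{kyz} V. Kala, P. Yatsyna, B. \.Zmija, \emph{Real quadratic fields with a universal quadratic form of given rank have density zero}, Amer. J. Math.

\bibitem{kim} B. M. Kim, \emph{Universal octonary diagonal forms over some real quadratic fields}, Comment. Math. Helv. \textbf{75} (2000).

\bibitem{kim-kim-park} B. M. Kim, M.-H. Kim, D. Park, \emph{Real quadratic fields admitting universal lattices of rank 7}, J. Number Theory \textbf{233} (2022).

\bibitem{kirschmer-lorch} M. Kirschmer, D. Lorch, \emph{Ternary quadratic forms over number fields with small class number}, J. Number Theory \textbf{161} (2016).

\bibitem{lagarias-odlyzko} J. C. Lagarias, A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in: Algebraic Number Fields, Academic Press, 1977.

\bibitem{liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

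\bibitem{odlyzko} A. M. Odlyzko, \emph{Some analytic estimates of class numbers and discriminants}, Invent. Math. \textbf{29} (1975).

\bibitem{odlyzko-survey} A. M. Odlyzko, \emph{Bounds for discriminants and related estimates for class numbers, regulators and zeros of zeta functions: a survey of recent results}, S\'em. Th\'eor. Nombres Bordeaux \textbf{2} (1990).

\bibitem{oller} M. Oller, \emph{Lower bounds on ranks of universal quadratic forms through geometry-of-numbers}, arXiv:2611.17965.

\bibitem{openai} OpenAI, \emph{The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$}, preprint, 2026.

\bibitem{poitou} G. Poitou, \emph{Sur les petits discriminants}, S\'em. Delange--Pisot--Poitou \textbf{18} (1976/77), exp. 6.

\bibitem{schneider} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{siegel} C. L. Siegel, \emph{Sums of $m$th powers of algebraic integers}, Ann. of Math. \textbf{46} (1945).

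\bibitem{vitale} R. A. Vitale, \emph{Expected absolute random determinants and zonoids}, Ann. Appl. Probab. \textbf{1} (1991).

\bibitem{washington} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Springer, 1997.

\bibitem{watson} G. L. Watson, \emph{Transformations of a quadratic form which do not increase the class-number}, Proc. London Math. Soc. \textbf{12} (1962).

\bibitem{yatsyna} P. Yatsyna, \emph{Universal quadratic forms have unbounded rank in every degree}, arXiv:2611.39917.

\end{thebibliography}

\end{document}
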